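\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\begin{abstract}
We prove that a Siegel Hecke eigenform of any degree that satisfies the Ramanujan conjecture has mass $O(r^\delta)$ within distance $r$ of any compact set that is thin along horospheres, uniformly in the form. The set may be fractal. Consequently, for every individual form of this kind, the $L^2$-norm on a compact part of the imaginary axis, of any proper totally geodesic submanifold, or of the smooth locus of any proper algebraic subvariety is smaller than the local bound by a power of the weight. The proof combines an amplifier supported on cones in the Bruhat--Tits building with Bourgain--Gamburd flattening.
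\end{abstract}

\title{Power Savings for Restriction Norms of Siegel Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
How much of its mass can an eigenfunction place near a submanifold? Local analysis gives a bound that is attained by wave packets. On an arithmetic manifold, Hecke eigenfunctions are expected to be far from this extreme. They should equidistribute, and often remain equidistributed after restriction. In higher rank, most of the evidence for holomorphic forms comes from averages over families or from lifts.

This article treats individual Siegel cusp forms of degree $n\geq2$. Let $\mathbb H^{(n)}$ be the Siegel upper half-space and let $M\subset\mathbb H^{(n)}$ be a compact $C^1$ submanifold, possibly with boundary, of real codimension $c$. For a non-zero cusp form $f$ of weight $k$ for $\Sp_{2n}(\mathbb Z)$, the \emph{restriction norm} is
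$$N_M(f):=\frac1{\Vert f\Vert_2^2}\int_M|f(Z)|^2\det(\operatorname{Im}Z)^k\,d\Vol_M(Z).$$
Holomorphy alone gives the \emph{local bound} $N_M(f)\ll k^{c/2}$.

For the whole imaginary axis in degree 2, Blomer and Corbett \cite{BC} computed the average of the restriction norm over Saito--Kurokawa lifts, and Felber \cite{Fe} computed it over all Hecke eigenforms of weight about $K$. Both averages have size $\log K$. Felber's family has about $K^4$ members, so his formula does not improve the local bound for any one of them.

We improve the local bound for each eigenform and for a very general $M$. Let $G=\Sp_{2n}(\mathbb R)/\{\pm1\}$, with a left-invariant Riemannian metric. Write $A_\rho$ for the $\rho$-neighborhood of a set $A$. Given $\beta>0$, we call a compact set $A\subset G$ \emph{$\beta$-thin} if
\begin{equation}\label{thin}
\Vol_N\{u\in N\mid\dist(u,1)\leq1,\ xu\in A_\rho\}\ll\rho^\beta
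\end{equation}
uniformly in $0<\rho\leq1$, in $x\in G$ and in the unipotent radical $N$ of a maximal parabolic subgroup of $G$. A compact subset of $\mathbb H^{(n)}$ is $\beta$-thin if its preimage in $G$ is. We call the orbits of the groups $N$ in $\mathbb H^{(n)}$ \emph{horospheres}.

\begin{proposition}\label{proThin}
A compact set $A\subset\mathbb H^{(n)}$ is $\beta$-thin for some $\beta>0$ in each of the following cases.
\begin{enumerate}
\item It lies in the zero set of a real analytic function, defined near $A$, that does not vanish identically on any non-empty open subset of a horosphere.
\item It lies in a proper complete totally geodesic submanifold, such as the imaginary axis.
\item It lies in the zero set of a non-zero Siegel modular form. This holds if its image lies in a proper algebraic subvariety of $\Sp_{2n}(\mathbb Z)\backslash\mathbb H^{(n)}$.
\item Its upper box dimension is less than $2n-1$.
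\end{enumerate}
\end{proposition}

A Hecke eigenform is \emph{tempered} if its normalized Satake parameters have absolute value 1 at every prime. By Weissauer \cite{We}, every cuspidal eigenform of degree 2 that is not a Saito--Kurokawa lift is tempered.

\begin{theorem}\label{thmRes}
Let $M$ be $\beta$-thin and of codimension $c$. There is $\delta=\delta(n,\beta)>0$ such that every tempered Hecke cusp form $f$ of degree $n$ and weight $k$ satisfies
$$N_M(f)\ll_Mk^{c/2-\delta}.$$
\end{theorem}

In degree 2, this gives $k^{3/2-\delta}$ on compact parts of the imaginary axis and $k^{1-\delta}$ on compact parts of a Humbert surface, unconditionally for all non-lifts. In degree $n\geq4$ it applies, for instance, to the Jacobian locus.

Theorem \ref{thmRes} follows from our main result, which has no archimedean hypothesis. Let $\Gamma$ be the image of $\Sp_{2n}(\mathbb Z)$ in $G$ and $X=\Gamma\backslash G$.

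\begin{theorem}\label{thmMass}
Let $A\subset X$ be the image of a $\beta$-thin set. There is $\delta=\delta(n,\beta)>0$ such that, for every tempered Hecke eigenfunction $\phi\in L^2(X)$ and every $0<r\leq1$,
$$\int_{A_r}|\phi(x)|^2dx\ll_Ar^\delta\Vert\phi\Vert_2^2.$$
\end{theorem}

The theorem therefore covers vector-valued forms as well, and the same bound holds for every weak limit of the normalized measures $|\phi|^2dx$. It rules out scarring on thin sets, with a polynomial rate. This is a step towards the Mass Equidistribution Conjecture of Cogdell and Luo \cite{CL} for forms that are not lifts. For Saito--Kurokawa lifts, that conjecture was proved under GRH by J\"a\"asaari, Lester and Saha \cite{JLS}.

Hecke operators were used to prevent concentration by Rudnick and Sarnak \cite{RS}, Bourgain and Lindenstrauss \cite{BL}, and Silberman and Venkatesh \cite{SV}. The amplification method of Iwaniec and Sarnak \cite{IS} was adapted to restriction norms by Marshall \cite{Ma}. These arguments count the Hecke translates that return to the given set. They require the set to be algebraic and its stabilizer to be small. The obstruction caused by a large stabilizer is isolated, for hyperbolic 4-manifolds, by Shem-Tov and Silberman \cite{SS}. De Faveri and Shem-Tov \cite{dFS} overcome it qualitatively for a family of lifts, and mention ongoing work with Marshall on general forms on these manifolds. A Humbert surface presents the same obstruction, since it comes from another real form of $\SO(4)\subset\SO(5)$. Theorem \ref{thmMass} needs neither an algebraic structure nor a small stabilizer.

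We do not prove mass equidistribution, nor the bound $N_M(f)\ll k^\epsilon$ on the imaginary axis that the averages suggest. Our $\delta$ is small and we have not computed it. The method does not apply to non-tempered forms or to sets that contain a piece of a horosphere.

The proof has three steps. First, a tempered eigenfunction is controlled at a vertex of the building by its values on \emph{any one} cone issuing from that vertex. Second, if $A_r$ has large mass, the cones issuing from $A_r$ at primes of size $L$ must overlap a great deal. We go out along a random cone and come back along another. This is a reversible Markov chain that never leaves $A_r$. A convexity argument shows that its steps increase the heights of rational lines, so the chain escapes from all proper subgroups. Third, the flattening lemma of Bourgain and Gamburd \cite{BG}, in the form proved in \cite{BdS,BISG}, shows that such a chain cannot stay in a set of positive codimension.

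Section \ref{sec2} deduces Theorem \ref{thmRes} from Theorem \ref{thmMass} and proves Proposition \ref{proThin}. Section \ref{sec3} contains the lemmas on cones, heights, Hecke points and flattening. The Markov chain is built in Section \ref{sec4}, and Section \ref{sec5} derives the contradiction.

\subsection{Notations and normalizations}
Let $\mathfrak g$ be the Lie algebra of $G$ and $D=\dim G$. We view $G$ as a group of $D\times D$ matrices through the adjoint representation on $\mathfrak{sp}_{2n}(\mathbb Z)$. Let $\Lambda$ be the image of $\Sp_{2n}(\mathbb Q)$ in $G$. For $\gamma\in\Lambda$, the least common denominator of its entries is $\den(\gamma)$. Haar measure gives $X$ volume 1. We identify $X$ with a Borel fundamental domain $\mathcal F\subset G$ in which compact subsets of $X$ are bounded. The image $A\subset X$ of a $\beta$-thin set again satisfies \eqref{thin}. Integrating over $x$ gives
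\begin{equation}\label{vol}
\Vol(A_\rho)\ll\rho^\beta.
\end{equation}

Let $K_p=\Sp_{2n}(\mathbb Z_p)$ and $\mathcal V_p=\Sp_{2n}(\mathbb Q_p)/K_p$, with base point $o$. By strong approximation, $\Lambda/\Gamma$ is the restricted product of the $\mathcal V_p$. We view each $\mathcal V_p$ as a subset of it. For $x\in G$ and $v=\gamma^{-1}\Gamma$, put $x\cdot v=\Gamma\gamma x\in X$. The map $v\mapsto x\cdot v$ is injective.

Characters and cocharacters of the diagonal torus are both identified with $\mathbb Z^n$, with its usual inner product. Thus $\lambda(p)=\diag(p^{\lambda_1},\dots,p^{\lambda_n},p^{-\lambda_1},\dots,p^{-\lambda_n})$. Let $I_p\subset K_p$ be the Iwahori subgroup that reduces modulo $p$ to the Borel subgroup of the \emph{negative} roots. For dominant $\lambda$ and $\xi\in K_p$, we define the sphere and the cone
$$\mathcal S_p(\lambda)=K_p\lambda(p)o,\qquad\mathcal C_p(\xi,\lambda)=\xi I_p\lambda(p)o.$$
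Put $d_p(\lambda)=p^{\sum_{\alpha>0}\langle\alpha,\lambda\rangle}$, so that $\#\mathcal S_p(\lambda)\asymp d_p(\lambda)$. Averaging the uniform probability measure on $\mathcal C_p(\xi,\lambda)$ over $\xi$ gives the one on $\mathcal S_p(\lambda)$. Two vertices $go$, $g'o$ are \emph{in position $\lambda$} if $g^{-1}g'\in K_p\lambda(p)K_p$. This relation is symmetric because $-1$ is in the Weyl group. The order of the Weyl group is $J=2^nn!$.

Implied constants may depend on $n$ and $A$, but never on $\phi$, $p$ or $r$.

\section{Restriction norm}\label{sec2}
\subsection{Reduction to a bound for the mass}
Let $F(Z)=|f(Z)|^2\det(\operatorname{Im}Z)^k$, $m=n(n+1)/2$ and $r=k^{-1/2}$. Move $Z$ to the origin of the bounded model of $\mathbb H^{(n)}$. There the weight $\det(1-w\bar w)^k$ is $\asymp1$ for $\Vert w\Vert\ll r$, so the mean value inequality gives
$$F(Z)\ll r^{-2m}\int_{\dist(Z,Z')\leq r}F(Z')\,d\Vol(Z').$$
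A ball of radius $r$ meets $M$ in a set of $M$-volume $O(r^{2m-c})$. Integrating over $M$, we obtain
$$N_M(f)\ll\frac{k^{c/2}}{\Vert f\Vert_2^2}\int_{M_r}F\,d\Vol.$$
This proves the local bound. Applying Theorem \ref{thmMass} to the usual lift of $f$ to $X$ proves Theorem \ref{thmRes}, with $\delta/2$ in place of $\delta$.

\subsection{Thin sets}
We prove Proposition \ref{proThin}. The groups $N$ are the conjugates of $n$ standard ones by the maximal compact subgroup. Hence they form a compact family.

(1) Pull the function back to a function $h$ on a neighborhood of the preimage $\tilde A\subset G$. For $x\in\tilde A$ and any $N$, the analytic function $u\mapsto h(xu)$ on $N$ vanishes to finite order at $1$. By compactness, there is $m$ such that some directional derivative of order at most $m$ is bounded below near $1$, uniformly in $x$ and $N$. Since $|h|\ll\rho$ on $\tilde A_\rho$, the van der Corput sublevel estimate gives \eqref{thin} with $\beta=1/m$.

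(2) Let $Y$ be the submanifold. The function $\dist(\cdot,Y)^2$ is real analytic. By (1) and analytic continuation, it suffices to show that $Y$ contains no orbit of any $N$. Otherwise $Y'=\bigcap_{u\in N}uY$ is a non-empty, complete, totally geodesic and $N$-invariant submanifold. The geodesic symmetry at a point of $Y'$ preserves $Y'$ and conjugates $N$ to the radical of an opposite parabolic subgroup. These two radicals generate $G$. Hence $Y'=\mathbb H^{(n)}$, a contradiction.

(3) By (1), it suffices to show that a modular form $h$ vanishing on a horosphere is zero. Write the horosphere as $xN\cdot i1_n$ with $N$ standard. For some $m\geq1$, the center of $N$ consists of the translations by $\diag(0,S)$ with $S$ real symmetric of size $m$. For $Z\in N\cdot i1_n$, the holomorphic function $S\mapsto h(x(Z+\diag(0,S)))$ vanishes for real $S$, and hence identically. Thus $h$ vanishes on $xNa_t\cdot i1_n$ for all $t>0$, where $a_t$ is the positive diagonal element with $a_t\cdot i1_n=i\diag(1_{n-m},t1_m)$. As $t\to0$, the expanding horospheres $\Gamma xNa_t$ become dense in $X$ by mixing (see \cite[Section 2]{KM}). So $h=0$. The second assertion holds because modular forms embed the Siegel modular variety in projective space.

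(4) For some $\alpha<2n-1$, the set $A_\rho$ is covered by $O(\rho^{-\alpha})$ balls of radius $2\rho$. Each contributes $O(\rho^{\dim N})$ to \eqref{thin}, since $N$ acts freely on $\mathbb H^{(n)}$. Finally, $\dim N=2m(n-m)+m(m+1)/2\geq2n-1$ for $1\leq m\leq n$.\qed

\section{Technical lemmas}\label{sec3}
\subsection{The cone inequality}
The first lemma rests on the classical fact that a Hecke polynomial annihilates the corresponding operator of Iwahori level.

\begin{lemma}\label{lemCone}
Let $\phi\in L^2(X)$ be a tempered Hecke eigenfunction, $\lambda$ dominant and $\xi\in K_p$. For almost every $x\in G$,
\begin{equation}\label{cone}
|\phi(x)|\leq2^J\sum_{j=1}^J\frac{d_p(j\lambda)^{1/2}}{\#\mathcal C_p(\xi,j\lambda)}\sum_{v\in\mathcal C_p(\xi,j\lambda)}|\phi(x\cdot v)|.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Phi(x,g)=\phi(x\cdot go)$ is square-integrable on $\Sp_{2n}(\mathbb Z[1/p])\backslash(G\times\Sp_{2n}(\mathbb Q_p))$. Under right translation by $\Sp_{2n}(\mathbb Q_p)$, it generates an irreducible unitary representation $\pi$. By hypothesis, $\pi$ is a constituent of a principal series induced from a unitary unramified character.

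Let $E$ be the projection onto the space $\pi^{I_p}$ of Iwahori-fixed vectors. By \cite[Section 2]{Ca}, this space is isomorphic to the Jacquet module for the negative Borel subgroup, and $E\pi(\lambda(p)^{-1})E$ corresponds to the action of $\lambda(p)^{-1}$. So $\dim\pi^{I_p}\leq J$, and all eigenvalues of this operator have absolute value $d_p(\lambda)^{-1/2}$. Taking adjoints, we see that the eigenvalues $z_i$ of
$$U=d_p(\lambda)^{1/2}E\pi(\lambda(p))E$$
on $\pi^{I_p}$ have absolute value 1. The Cayley--Hamilton identity $\prod_i(1-U/z_i)=0$ gives
$$\Phi=\sum_{j=1}^Jc_jU^j\Phi,\qquad|c_j|\leq2^J.$$
By the Iwahori factorization, $U^j=d_p(j\lambda)^{1/2}E\pi(\lambda(p)^j)E$. Evaluating at $(x,\xi)$ proves the lemma.
\end{proof}

\subsection{Heights along cones}
The group $G$ acts on $\End(\mathfrak g)$ by left multiplication. Decompose the exterior algebra of $\End(\mathfrak g)$ into irreducible representations over $\mathbb Q$. They are absolutely irreducible because the group is split. Let $\mathcal W$ be the finite list of the non-trivial ones.

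For $W\in\mathcal W$, let $\varpi_W\neq0$ be the highest weight. Fix a $\Gamma$-stable lattice in $W(\mathbb Q)$. It defines a $K_p$-invariant norm $|\cdot|_p$ for every $p$. Fix also a Euclidean norm $|\cdot|_\infty$. The height
$$\hgt(e)=|e|_\infty\prod_p|e|_p$$
of a non-zero $e\in W(\mathbb Q)$ depends only on the line $\mathbb Qe$. For $v=go\in\mathcal V_p$, define the integer $b_e(v)=\log_p|g^{-1}e|_p$.

\begin{lemma}\label{lemHeight}
Let $p$ be large in terms of $n$. Let $W\in\mathcal W$, $\varpi=\varpi_W$ and $0\neq e\in W(\mathbb Q)$.
\begin{enumerate}
\item If $u,v\in\mathcal V_p$ are in position $\lambda$, then $|b_e(u)-b_e(v)|\leq\langle\varpi,\lambda\rangle$.
\item For all $\xi\in K_p$ outside a set of probability $O(1/p)$, we have $b_e(v)=b_e(o)+\langle\varpi,\lambda\rangle$ for every dominant $\lambda$ and every $v\in\mathcal C_p(\xi,\lambda)$.
\item Given $v\in\mathcal V_p$ and $j\geq1$, at most one vertex $u$ in position $j\varpi$ with $v$ satisfies $b_e(u)=b_e(v)-j|\varpi|^2$.
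\end{enumerate}
\end{lemma}

\begin{proof}
For large $p$, the lattice over $\mathbb Z_p$ is the sum of its weight spaces. If $e'=\sum_\mu e'_\mu$ is the weight decomposition of a vector, then
\begin{equation}\label{max}
\log_p|\lambda(p)^{-1}e'|_p=\max_\mu\big(\log_p|e'_\mu|_p+\langle\mu,\lambda\rangle\big).
\end{equation}
Together with the symmetry of the position, this gives (1).

For (2), scale $e$ so that $|e|_p=1$. By irreducibility, the $\Gamma$-translates of the highest weight coordinate span a sublattice of finite index in the dual lattice. Hence, for large $p$, the function $\xi\mapsto(\xi^{-1}e)_\varpi\bmod p$ is a non-zero polynomial function of bounded degree on $\Sp_{2n}(\mathbb F_p)$. It vanishes on a proportion $O(1/p)$ of the group. The negative Borel subgroup multiplies the highest weight coordinate by a character. So if $(\xi^{-1}e)_\varpi$ is a unit, then $(g^{-1}\xi^{-1}e)_\varpi$ is a unit for all $g\in I_p$. Now apply \eqref{max}.

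For (3), we use the Bruhat--Tits building over $\mathbb Q_p(\sqrt p)$, which is a CAT(0) space \cite{BT}. The definition of $b_e$, Equation \eqref{max} and part (1) extend to the orbit of $o$ over this field, with $\lambda\in\frac12\mathbb Z^n$. Vertices in position $\lambda$ are at distance $|\lambda|$, so $b_e$ is $|\varpi|$-Lipschitz on this orbit. Suppose that $u=go$ and $u'=g\lambda(p)o$ are two distinct solutions. Their midpoint is the vertex $w=g\lambda(\sqrt p)o$. The right-hand side of \eqref{max} is convex in $\lambda$, so $b_e(w)\leq b_e(v)-j|\varpi|^2$. On the other hand, the CAT(0) inequality gives $\dist(v,w)<j|\varpi|$. This contradicts the Lipschitz bound.
\end{proof}

\subsection{Hecke points in a thin set}
The next lemma is the only place where we need \eqref{thin} rather than \eqref{vol}. It is essential that the base point may be anywhere in the cusp.

\begin{lemma}\label{lemHecke}
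Let $A$ be as in Theorem \ref{thmMass}. There is $0<\eta\leq1/8$, depending only on $n$ and $\beta$, such that for all $z\in G$, all $p$ and all dominant $\lambda\neq0$,
$$\#\{v\in\mathcal S_p(\lambda)\mid z\cdot v\in A_{1/p}\}\ll p^{-4\eta}\#\mathcal S_p(\lambda).$$
\end{lemma}

\begin{proof}
Let $T$ be the operator that averages over $\mathcal S_p(\lambda)$. It commutes with right translations. By \cite[Theorem 1.1]{COU}, its norm on functions of mean zero in $L^2(X)$ is $O(p^{-\theta})$ for some $0<\theta=\theta(n)<1$. We must bound $T1_{A_{1/p}}(z)$, and we may assume that $p$ is large and that $z$ lies in a Siegel set. Let $a$ be the diagonal part of $z$ and $y=\max_\alpha\alpha(a)$, where $\alpha$ runs over the simple roots. The injectivity radius at $z$ is $\gg(1+y)^{-C_0}$ for some $C_0=C_0(n)\geq1$. Put $b=\theta/(C_0D)$.

Suppose that $y\leq p^b$. Choose $\rho\asymp p^{-\theta/D}$ below the injectivity radius. We have $T1_{A_{1/p}}(z)\leq T1_{A_{2\rho}}(zu)$ when $\dist(u,1)\leq\rho$. Averaging over these $u$ and using \eqref{vol}, we get
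$$T1_{A_{1/p}}(z)\ll\rho^\beta+p^{-\theta}\rho^{-D/2}\ll p^{-\theta\beta/D}+p^{-\theta/2}.$$

Suppose next that $\alpha(a)>p^b$ for a simple root $\alpha$. Let $N_\alpha$ be the radical of the corresponding standard maximal parabolic subgroup and $N=z^{-1}N_\alpha z$. The lattice $z^{-1}(\Gamma\cap N_\alpha)z\subset N$ fixes $\Gamma z$. It has a fundamental domain within distance $O(p^{-b})$ of $1$. Thus, for a suitable $\rho\asymp p^{-b}$,
$$T1_{A_{1/p}}(z)\leq T1_{A_\rho}(zu)\qquad\text{for all }u\in N.$$
Average over the unit ball of $N$ and apply \eqref{thin} at each point $z\cdot v$. This gives the bound $O(p^{-b\beta})$.
\end{proof}

\subsection{Flattening}
Let $\Vert\cdot\Vert$ be the Hilbert--Schmidt norm, $H^{(\rho)}$ the $\rho$-neighborhood of $H\subset G$ for this norm, and $P_\tau$ the indicator function of $\{g\in G\mid\Vert g-1\Vert\leq\tau\}$ divided by its volume. On compact sets, this distance is comparable to $\dist$. The following result rests on the product theorem of de Saxc\'e \cite{dS}. It was proved for compact groups in \cite[Lemma 2.5]{BdS}.

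\begin{lemma}[\cite{BISG}, Section 4]\label{lemBISG}
Given $\alpha,\kappa>0$, there is $\zeta>0$ such that the following holds for every compact $B\subset G$ and all sufficiently small $\tau$. Let $\sigma$ be a symmetric probability measure on $B$ with $\Vert\sigma*P_\tau\Vert_2\geq\tau^{-\alpha}$. Suppose that $\sigma*\sigma(H^{(\rho)})\leq\tau^{-\zeta}\rho^\kappa$ for all $\rho\geq\tau$ and all proper closed connected subgroups $H$ of $G$. Then
$$\Vert\sigma*\sigma*P_\tau\Vert_2\leq\tau^\zeta\Vert\sigma*P_\tau\Vert_2.$$
\end{lemma}

We verify the hypothesis on subgroups by means of a contraction inequality, in the spirit of Eskin and Margulis \cite{EM}. The Diophantine step and the iteration follow the Bourgain--Gamburd scheme.

\begin{lemma}\label{lemFlat}
Given $\alpha,c_0>0$, there are positive integers $a,l$ such that the following holds for every compact $B\subset G$ and all sufficiently large $Q$. Let $\sigma$ be a symmetric probability measure on $\{\gamma\in\Lambda\cap B\mid\den(\gamma)\leq Q\}$. Suppose that, for some $s>0$,
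\begin{equation}\label{drift}
\sum_\gamma\sigma(\gamma)\hgt(\gamma e)^{-s}\leq Q^{-c_0}\hgt(e)^{-s}\qquad(W\in\mathcal W,\ 0\neq e\in W(\mathbb Q)).
\end{equation}
Then $\Vert\sigma^{*l}*P_\tau\Vert_2\leq\tau^{-\alpha}$ for $Q^{-a}/2\leq\tau\leq Q^{-a}$.
\end{lemma}

\begin{proof}
Put $C_1=2D^4+1$ and $\kappa=c_0/C_1$. Let $\zeta$ be given by Lemma \ref{lemBISG}, and put $a=\lceil c_0/\zeta\rceil$ and $l=2^{\lceil D/\zeta\rceil}a$. All the products below have bounded length, so they lie in a compact set independent of $Q$.

Let $H$ be a proper closed connected subgroup, $1\leq j\leq a$, $\rho\leq Q^{-C_1j}$ and $g$ a product of at most $2l$ elements of $B$. Let $S$ be the set of $\gamma$ in the support of $\sigma^{*j}$ with $g\gamma\in H^{(\rho)}$. We claim that
\begin{equation}\label{escape}
\sigma^{*j}(S)\leq Q^{-c_0j}.
\end{equation}
Let $\mathcal A\subset\End(\mathfrak g_{\mathbb Q})$ be the unital $\mathbb Q$-algebra generated by $S^{-1}S$. It is spanned by the products of at most $D^2$ generators. These have denominator at most $Q^{2jD^2}$ and are within $O(\rho)$ of $H$. The group $H$ preserves a non-zero proper subspace of $\mathfrak g$, namely its Lie algebra, or any line if $H$ is trivial. So $H$ lies in a linear hyperplane of $\End(\mathfrak g)$. Any $D^2$ of our products, viewed as vectors, therefore have determinant $O(\rho)$. This determinant is rational with denominator at most $Q^{2jD^4}$, so it vanishes for large $Q$. Thus $\mathcal A\neq\End(\mathfrak g_{\mathbb Q})$.

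By Burnside's theorem, $G$ spans $\End(\mathfrak g)$. Since $1\in\mathcal A$, the subspace $\mathcal A\otimes\mathbb R$ is not $G$-invariant. Its Pl\"ucker vector therefore has a non-zero rational component $e$ in some $W\in\mathcal W$. Every element of $S^{-1}S$ preserves $\mathcal A$, and hence the line $\mathbb Qe$. By the symmetry of $\sigma$ and $2j$ applications of \eqref{drift},
$$\sigma^{*j}(S)^2\leq\sigma^{*2j}\{\gamma\mid\hgt(\gamma e)=\hgt(e)\}\leq Q^{-2c_0j}.$$
This proves \eqref{escape}, which is also trivially true for $j=0$.

Now let $a\leq l'\leq l$ and $\tau\leq\rho\leq1$. Take $j=\lfloor\log(1/\rho)/(C_1\log Q)\rfloor\leq a$. Writing $\sigma^{*2l'}=\sigma^{*(2l'-j)}*\sigma^{*j}$, we obtain
$$\sigma^{*2l'}(H^{(\rho)})\leq Q^{-c_0j}\leq Q^{c_0}\rho^\kappa\leq\tau^{-\zeta}\rho^\kappa.$$
The last bound is trivial for $\rho>1$. The norm $\Vert\sigma^{*l'}*P_\tau\Vert_2$ is non-increasing in $l'$ and is $O(\tau^{-D/2})$. If it exceeded $\tau^{-\alpha}$ at $l'=l$, we could apply Lemma \ref{lemBISG} to $\sigma^{*l'}$ for $l'=a,2a,\dots,l/2$. This would give $\Vert\sigma^{*l}*P_\tau\Vert_2\ll\tau^{D/2}$, a contradiction.
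\end{proof}

\section{The Markov chain}\label{sec4}
From now on, $A$ and $\phi$ are as in Theorem \ref{thmMass} with $\Vert\phi\Vert_2=1$, and $\eta$ is given by Lemma \ref{lemHecke}. Fix a compact set $\Omega\subset G$ containing $A_1\subset\mathcal F$. Let $L=r^{-\omega}$, where $0<\omega\leq1/2$ will be chosen in Section \ref{sec5} in terms of $n$ and $\beta$. We may assume that $r$ is small in terms of $A$ and $\omega$. Suppose that
\begin{equation}\label{large}
\int_{A_r}|\phi|^2dx\geq L^{-\eta/2}.
\end{equation}

\begin{proposition}\label{proChain}
There are $s>0$ and $C\geq1$, depending only on $n$ and $\beta$, with the following property. If \eqref{large} holds, there is a random triple $(x,x',\chi)$ with $x,x'\in A_{2r}\subset\mathcal F$ and $\chi\in\{0,1\}$ such that:
\begin{enumerate}
\item $(x',x,\chi)$ has the same law as $(x,x',\chi)$;
\item $\gamma=x'x^{-1}$ belongs to $\Lambda$ and $\den(\gamma)\leq L^C$;
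\item $\mathbb P(\chi=0)\ll L^{-\eta}$;
\item $\mathbb E\big(\chi\hgt(\gamma e)^{-s}\mid x\big)\leq L^{-s}\hgt(e)^{-s}$ for all $W\in\mathcal W$ and $0\neq e\in W(\mathbb Q)$.
\end{enumerate}
\end{proposition}

The proof takes up the rest of this section.

\subsection{Smoothing}
Let $\psi(x)\geq0$ be the square root of the average of $|\phi(xu)|^2$ over $\dist(u,1)\leq r$. Then
$$\int_X\psi^2dx=1,\qquad\int_{A_{2r}}\psi^2dx\geq L^{-\eta/2},\qquad\psi\ll r^{-D/2}\text{ on }A_{2r}.$$
By Minkowski's inequality, \eqref{cone} holds at every point with $\psi$ in place of $|\phi|$. The points with $\psi\leq L^{-\eta}$ contribute at most $L^{-2\eta}$ to the integral. The other values of $\psi$ on $A_{2r}$ lie in $O(\log(1/r))$ dyadic intervals. Hence there is a Borel set $A'\subset A_{2r}$ on which $\psi$ is positive and varies by a factor of at most 2, and such that
$$m_0:=\int_{A'}\psi^2dx\geq L^{-\eta}.$$

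\subsection{One step}
Fix $W'\in\mathcal W$ and write $\lambda=\varpi_{W'}$. Let $\mathcal P$ be the set of primes in $[L,2L]$, and $d_j=L^{\sum_{\alpha>0}\langle\alpha,j\lambda\rangle}$. Thus $d_p(j\lambda)\asymp d_j$ for $p\in\mathcal P$ and $j\leq J$.

Choose $x\in A'$ with density $\psi^2/m_0$. Choose $p\in\mathcal P$ uniformly and $\xi\in K_p$ according to Haar measure. Then choose a pair $(j,v)$, with $1\leq j\leq J$ and $v\in\mathcal C_p(\xi,j\lambda)$, with probability proportional to
$$\frac{d_p(j\lambda)^{1/2}\psi(x\cdot v)}{\#\mathcal C_p(\xi,j\lambda)}.$$
Put $y=x\cdot v$. By \eqref{cone}, the sum of these weights is at least $2^{-J}\psi(x)$ \emph{for every} $\xi$. Let $q(x;j,y)$ be the probability of obtaining $(j,y)$ from $x$. The points $x$ and $y$ determine $p$ and $v$, so averaging over $\xi$ gives
\begin{equation}\label{forward}
q(x;j,y)\ll\frac{\psi(y)}{\#\mathcal P\,d_j^{1/2}\,\psi(x)}.
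\end{equation}
Left translations preserve Haar measure. Therefore $(j,y)$ has density
$$w(j,y)=\frac1{m_0}\sum_{x\in A'}q(x;j,y)\psi(x)^2,$$
where the sum has finitely many non-zero terms.

Given $(j,y)$, let $x'$ be a conditionally independent copy of $x$. It takes a given value with probability $q(x';j,y)\psi(x')^2/(m_0w(j,y))$. Put $\chi=1$ if $w(j,y)\geq L^{-\eta}\psi(y)^2$, and $\chi=0$ otherwise. We call $(x,x',\chi)$ a \emph{step of type $W'$}.

Its law is symmetric in $x$ and $x'$, and $\mathbb P(\chi=0)\leq JL^{-\eta}$. We have $x'=x\cdot v'$, where $v'$ is obtained from $v$ by moving its component at one prime $p'\in\mathcal P$ to a vertex in position $j\lambda$. So $\gamma=x'x^{-1}$ lies in $\Lambda\cap\Omega\Omega^{-1}$ and has denominator $L^{O(1)}$. Applying \eqref{forward} twice, we find that for given $x$, each outcome $(j,y,x')$ with $\chi=1$ has probability
\begin{equation}\label{path}
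\ll\frac{\psi(y)^2}{(\#\mathcal P)^2d_j\,m_0w(j,y)}\cdot\frac{\psi(x')}{\psi(x)}\ll\frac{L^{2\eta}}{(\#\mathcal P)^2d_j}.
\end{equation}

\subsection{Growth of heights}
\begin{lemma}\label{lemStep}
There is $s=s(n,\beta)>0$ such that, for a step of type $W'$, every $x\in A'$, every $W\in\mathcal W$ and every $0\neq e\in W(\mathbb Q)$,
$$\mathbb E\left(\chi\Big(\frac{\hgt(\gamma e)}{\hgt(e)}\Big)^{-s}\,\Big|\,x\right)\ll\begin{cases}L^{-s}&\text{if }W=W',\\1&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
Let $\Delta$ be the increase of $b_e$ in the outward move at $p$, and $\Delta'$ its decrease in the return move at $p'$. They are integers of absolute value at most $j\langle\varpi_W,\lambda\rangle$ by Lemma \ref{lemHeight}(1). Since $\gamma$ is bounded in $G$ and $p\asymp p'\asymp L$,
$$\frac{\hgt(\gamma e)}{\hgt(e)}\asymp L^{\Delta-\Delta'}.$$
This is always $\gg L^{-C_2}$ for some $C_2=C_2(n)$. The direction $\xi$ is Haar distributed, so Lemma \ref{lemHeight}(2) gives $\Delta=j\langle\varpi_W,\lambda\rangle\geq\Delta'$ with probability $1-O(1/L)$. Take $s=\min(2\eta,1/(C_2+1))$. The exceptional directions contribute $O(L^{C_2s-1})=O(L^{-s})$. This proves the second bound.

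Now let $W=W'$. It suffices to show that the event $\{\chi=1,\ \Delta'=j|\lambda|^2\}$ has probability $O(L^{-2\eta})$. We count its outcomes for each $j$.

First suppose that $p'=p$. By Lemma \ref{lemHeight}(3), $v'$ is determined by $v$. This gives $O(\#\mathcal P\,d_j)$ outcomes.

Next suppose that $p'\neq p$. Then $v'$ has component $v$ at $p$ and a component $u\in\mathcal S_{p'}(j\lambda)$ at $p'$. By Lemma \ref{lemHeight}(3), $u$ is determined by $e$, $j$ and $p'$. In particular, it does not depend on $v$. As $v$ varies, $x'$ therefore runs over the Hecke neighbors of type $j\lambda$ at $p$ of the single point $x\cdot u$. Since $x'\in A_{2r}\subset A_{1/p}$, Lemma \ref{lemHecke} leaves $O(L^{-4\eta}d_j)$ choices of $v$. This gives $O((\#\mathcal P)^2L^{-4\eta}d_j)$ outcomes.

By \eqref{path}, the event has probability $\ll L^{2\eta}((\#\mathcal P)^{-1}+L^{-4\eta})\ll L^{-2\eta}$.
\end{proof}

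All types of steps have the same stationary measure $\psi^21_{A'}dx/m_0$. Write $\mathcal W=\{W_1,\dots,W_h\}$ and perform successive steps of types $W_1,\dots,W_h,W_h,\dots,W_1$. Let $x,x'$ be the first and last points, and let $\chi$ be the product of the $2h$ indicators. The sequence of types is a palindrome, which gives Proposition \ref{proChain}(1). Parts (2) and (3) follow from the corresponding properties of one step. Conditioning successively and applying Lemma \ref{lemStep}, we bound the expectation in (4) by $O(L^{-2s})\hgt(e)^{-s}$. This proves Proposition \ref{proChain}.

\section{Expansion of the chain}\label{sec5}
We show that the triple of Proposition \ref{proChain} cannot exist if $\omega$ is small. Its increment $\gamma$ depends on the position $x$, whereas Lemma \ref{lemFlat} concerns independent increments. We remove this dependence at a suitable scale by pigeonholing an entropy, a device familiar from the entropy decrement argument of \cite{Ta}.

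\subsection{Choice of the scale}
Let $a,l$ be given by Lemma \ref{lemFlat} with $\alpha=\beta/4$ and $c_0=s/(2C)$. Put
$$\epsilon=\min\left(\frac\beta{8l},\frac1{2l(D^2+4)}\right).$$
For large $L$, the pair $(\gamma,\chi)$ takes at most $L^{C_3}$ values, where $C_3=C(D^2+2)$. Define
$$i_0=\lceil C_3\epsilon^{-2}\rceil,\qquad t_i=\lceil\epsilon^{-2}\rceil^i,\qquad\omega=\frac1{2aCt_{i_0}}.$$
All these numbers depend only on $n$ and $\beta$. For $0\leq i\leq i_0$, let $\tau_i$ be the largest power of 2 not exceeding $L^{-aCt_i}$. Then $2r\leq\tau_{i_0}$ for small $r$.

Let $\mathcal D_i$ be the partition of $\Omega$ by the dyadic cubes of side $\tau_i$ in the space of matrices, and $\mathcal D_i(x)$ the cell containing $x$. There are $O(\tau_i^{-D^2})$ cells, and a set of diameter $O(\tau_i)$ meets $O(1)$ of them. Write $\mathbf H$ for Shannon entropy. The numbers
$$h_i=\mathbf H\big((\gamma,\chi)\mid\mathcal D_i(x)\big)$$
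are non-increasing and lie in $[0,C_3\log L]$. Hence, for some $1\leq i\leq i_0$,
\begin{equation}\label{decrement}
h_{i-1}-h_i\leq\epsilon^2\log L.
\end{equation}
Fix this $i$ and put $t=t_i$, $\tau=\tau_i$ and $Q=L^{Ct}$.

\subsection{Comparison with independent steps}
We construct a sequence of triples $(x_m,x'_m,\chi_m)$, $m\geq1$. The first has the law of Proposition \ref{proChain}. Given the first $m$, the next has the same law conditioned on $\mathcal D_i(x_{m+1})=\mathcal D_i(x'_m)$. By Proposition \ref{proChain}(1), each triple has the original law. Moreover, the law of the first $t$ triples is unchanged if we reverse their order and exchange each $x_m$ with $x'_m$.

Put $\gamma_m=x'_mx_m^{-1}$. Left translations are isometries, so by induction
\begin{equation}\label{shadow}
\dist(\gamma_m\cdots\gamma_1z,x'_m)\leq\dist(z,x_1)+O(m\tau)\qquad(z\in G).
\end{equation}

Let $\sigma$ be the law of $\gamma_t\cdots\gamma_1$ conditioned on $\chi_1=\dots=\chi_t=1$. This event has probability $1-O(tL^{-\eta})\geq1/2$. The measure $\sigma$ is symmetric by reversibility. It is supported on elements of denominator at most $Q$, which lie in a fixed compact set by \eqref{shadow}. Applying Proposition \ref{proChain}(4) $t$ times gives
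$$\sum_\gamma\sigma(\gamma)\hgt(\gamma e)^{-s}\leq2L^{-st}\hgt(e)^{-s}\leq Q^{-c_0}\hgt(e)^{-s}.$$
Lemma \ref{lemFlat} therefore shows that
\begin{equation}\label{flat}
\Vert\sigma^{*l}*P_\tau\Vert_2\leq\tau^{-\beta/4}.
\end{equation}

Consider the word $\mathbf w=((\gamma_m,\chi_m))_{m\leq t}$ and the initial cell $\mathbf c=\mathcal D_i(x_1)$. The chain rule and the Markov property give
$$\mathbf H(\mathbf w\mid\mathbf c)\geq th_i.$$
On the other hand, by \eqref{shadow}, the coarser cell $\mathcal D_{i-1}(x_1)$ and the first $m-1$ letters of $\mathbf w$ confine $x_m$ to a set of diameter $O(\tau_{i-1}+t\tau)=O(\tau_{i-1})$. They determine $\mathcal D_{i-1}(x_m)$ up to $O(1)$ choices. Hence
$$\mathbf H(\mathbf w)\leq D^2\log(1/\tau_{i-1})+th_{i-1}+O(t).$$
We have $t\log L\leq\log(1/\tau)$ and $\log(1/\tau_{i-1})\leq\epsilon^2\log(1/\tau)+1$. With \eqref{decrement}, this bounds the mutual information for large $L$:
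$$\mathbb E\log\frac{\mathbb P(\mathbf w\mid\mathbf c)}{\mathbb P(\mathbf w)}=\mathbf H(\mathbf w)-\mathbf H(\mathbf w\mid\mathbf c)\leq(D^2+2)\epsilon^2\log(1/\tau).$$
The negative part of this logarithm has expectation at most 1, because the reciprocal of the quotient has expectation at most 1.

Call the block of $t$ triples \emph{good} if $\chi_1=\dots=\chi_t=1$ and $\mathbb P(\mathbf w\mid\mathbf c)\leq\tau^{-\epsilon}\mathbb P(\mathbf w)$. By Markov's inequality, it is good with probability at least $1-(D^2+4)\epsilon$ for large $L$. By definition, for every initial cell and every $\gamma$,
\begin{equation}\label{dominate}
\mathbb P(\text{good},\ \gamma_t\cdots\gamma_1=\gamma\mid\mathbf c)\leq\tau^{-\epsilon}\sigma(\gamma).
\end{equation}

\subsection{End of the proof}
Run the chain for $l$ consecutive blocks. By stationarity and the choice of $\epsilon$, all of them are good with probability at least $1/2$.

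Choose a point $z$ in each possible initial cell. By \eqref{shadow}, the point $\gamma_{lt}\cdots\gamma_1z$ always lies in a neighborhood $E\subset G$ of $A_{2r}\subset\mathcal F$ of radius $O(\tau)$. Given the past, the law of a block depends only on its initial cell. Applying \eqref{dominate} to each block gives
$$\frac12\leq\tau^{-\epsilon l}\sup_{z\in\Omega}\sigma^{*l}(Ez^{-1}).$$
If $\gamma z\in E$ and $\Vert g-1\Vert\leq\tau$, then $\gamma gz$ lies in a neighborhood $E'$ of $E$ of radius $O(\tau)$. The set $E'$ is bounded and projects into $A_{O(\tau)}$, because $2r\leq\tau$. So it has volume $O(\tau^\beta)$ by \eqref{vol}. The Cauchy--Schwarz inequality and \eqref{flat} give
$$\sigma^{*l}(Ez^{-1})\leq\int_{E'z^{-1}}\sigma^{*l}*P_\tau\ll\tau^{\beta/2}\tau^{-\beta/4}.$$
Since $\epsilon l\leq\beta/8$, we conclude that $1\ll\tau^{\beta/8}$. This is false for small $r$, uniformly in $\phi$.

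Therefore \eqref{large} fails for all small $r$, that is,
$$\int_{A_r}|\phi|^2dx<r^{\omega\eta/2}.$$
This proves Theorem \ref{thmMass} with $\delta=\omega\eta/2$, and hence Theorem \ref{thmRes}.\qed

\end{document}
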